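\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm{d}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Su}{\mathcal{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{\bf Sharp asymptotics for epidemic and Fisher-KPP fronts\\ in a slowly varying landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
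We study the Kermack-McKendrick model with age of infection and nonlocal contacts in $\R^d$, when the density of susceptibles varies on a large scale $1/\eps$. For every smooth supercritical landscape, and at every point outside the initial outbreak, the epidemic arrives at time $T_0/\eps+T_1/\eps^{1/3}+o(\eps^{-1/3})$. Here $T_0$ is given by geometric optics, and $T_1$ is an explicit integral along optimal paths, involving the first zero of the Airy function. If $T_1=0$, the correction is at most logarithmic. The results also hold for the classical Fisher-KPP equation, where they give the optimal rate of convergence of the front in the limit of Freidlin and Evans-Souganidis.
\end{abstract}

{\small {\bf Keywords:} Sharp asymptotics; age of infection; heterogeneous media; geometric optics; Airy function.}

\section{Introduction and main results}

This paper is about the time an epidemic needs to reach a distant place, when the population it crosses is unevenly distributed. For $d\ge1$ and small $\eps>0$, we consider
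\begin{equation}\label{km}
\left\{\begin{aligned}
&\partial_t\rho+\partial_i\rho=-\mu(i)\rho,&&t>0,\ i\in(0,i_\dagger),\ y\in\R^d,\\
&\rho(t,0,y)=\Su(\eps y)\Big(1-\exp\Big(-\int_0^{i_\dagger}\tau(i)\,\K*\rho(t,i,y)\,\md i\Big)\Big),&&t>0,\ y\in\R^d,
\end{aligned}\right.
\end{equation}
with initial datum $\rho_0$. This is the spatial Kermack-McKendrick model \cite{KMcK}, written for the cumulative density $\rho$ of individuals with age of infection $i$. The rates of recovery and of infection are $\mu$ and $\tau$, the contact kernel is $\K$, and $\Su$ is the initial density of susceptibles. We call $\Su$ the landscape. The same proof will cover the Fisher-KPP equation
\begin{equation}\label{kpp}
\partial_tu=\Delta u+r(\eps y)\,u(1-u),\qquad t>0,\ y\in\R^d,
\end{equation}
with initial datum $u_0$.

For constant $\Su$, the spreading speed $c_*$ goes back to Diekmann \cite{Diek} and Thieme \cite{Thieme}. In dimension one, Faye, Roquejoffre and Zhang \cite{FRZ} recently located the level sets at $c_*t-\frac3{2\alpha_*}\ln t+O(1)$, where $\alpha_*$ is the decay rate of the minimal wave. The transport model thus shares Bramson's logarithmic delay \cite{Bram} with the Fisher-KPP equation. Real populations are not uniform, and we ask what replaces this delay when they are not.

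We make the following assumptions.
\begin{itemize}
\item[(i)] $0<i_\dagger<\infty$. The function $\mu\ge0$ is locally integrable on $[0,i_\dagger)$, and $\tau\ge0$ is bounded. We set $\pi(i)=\exp(-\int_0^i\mu)$ and $\omega=\tau\pi$, extended by $0$.
\item[(ii)] $\K\ge0$ is even, compactly supported, and has integral $1$.
\item[(iii)] $\Su$ and $r$ are of class $C^2$ and bounded, together with their first two derivatives. Moreover $\inf\Su\cdot\int\omega>1$ and $\inf r>0$.
\item[(iv)] $G\subset\R^d$ is a nonempty compact set. The initial data are continuous and may depend on $\eps$. They satisfy $0\le\rho_0\le C\pi$ and $0\le u_0\le1$, and they vanish at distance more than $C$ from $G/\eps$.
\item[(v)] For all $g\in G$, we have $\rho_0(i,y+g/\eps)\ge\rho_\flat(i,y)$ and $u_0(y+g/\eps)\ge u_\flat(y)$. Here $\rho_\flat,u_\flat$ are fixed continuous nonnegative functions with compact support, $\iint\tau\rho_\flat>0$ and $\int u_\flat>0$.
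\end{itemize}
The case $G=\{0\}$ is that of a fixed localized outbreak, as in \cite{FRZ}. No symmetry, monotonicity or nondegeneracy is required of the landscape, and no regularity is required of $G$.

For \eqref{km} we write $u(t,y)=\rho(t,0,y)$, so that $\rho(t,i,y)=\pi(i)u(t-i,y)$ for $t>i$. Let $u_*(x)$ be the local equilibrium. It is the positive root of $u=\Su(x)(1-e^{-u\int\omega})$ for \eqref{km}, and it is $1$ for \eqref{kpp}. Fix a level $\ell\in(0,1)$. The first and last passage times at the point $x/\eps$ are
\[
t^-_\eps(x)=\inf\{t>0:\ u(t,x/\eps)\ge\ell u_*(x)\},\qquad t^+_\eps(x)=\sup\{t>0:\ u(t,x/\eps)<\ell u_*(x)\}.
\]

The dispersion relation defines a Hamiltonian $h(x,p)$, strictly convex in $p$:
\[
\Su(x)\int\K(z)e^{p\cdot z}\md z\int\omega(i)e^{-h(x,p)i}\md i=1\quad\text{for \eqref{km}},\qquad h(x,p)=r(x)+|p|^2\quad\text{for \eqref{kpp}}.
\]
Let $L(x,v)=\sup_p\,(p\cdot v-h(x,p))$. An absolutely continuous path $X:[0,T]\to\R^d$ is \emph{admissible} if
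\begin{equation}\label{adm}
E(\sigma):=-\int_0^\sigma L(X,\dot X)\ \ge0\qquad\text{for all }\sigma\in[0,T].
\end{equation}
We call $E$ the reserve. Informally, $e^{E(\sigma)/\eps}$ counts the chains of infection that can be traced back along $X$ up to $\sigma$, and this number should never fall below one. For $x\notin G$, let $T_0(x)$ be the least duration of an admissible path from $x$ to $G$. The paths achieving it are called \emph{optimal}.

We recall what is known for \eqref{kpp} and related equations. The limit $\eps t^\pm_\eps\to T_0$ belongs to the geometric optics theory of Freidlin \cite{Fr} and Evans and Souganidis \cite{ES}. See \cite{FL} for the formulation with the running constraint \eqref{adm}, and \cite{PS} for nonlocal dispersal. The next term is logarithmic in homogeneous media \cite{Bram,Gart,AD}, in one-dimensional periodic media \cite{HNRR}, and in the shifting environments of \cite{LW}.

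For coefficients that vary slowly with \emph{time only}, in dimension one, Fang and Zeitouni \cite{FZ} discovered a delay of order $t^{1/3}$, and conjectured that no larger correction occurs. Its coefficient involves the Airy function. It was found by Nolen, Roquejoffre and Ryzhik \cite{NRR}, by Maillard and Zeitouni \cite{MZ}, who also obtained the subsequent logarithm, and by Mallein \cite{Mal} for general time-inhomogeneous branching random walks. These are the closest earlier works. In them the medium does not depend on the path that is followed. For a general spatial landscape, we know of no result beyond the leading order, even for \eqref{kpp}.

To describe the next term, we attach to an optimal path the functions
\[
p=L_v(X,\dot X),\qquad \gamma=h(X,p),\qquad \nu=p\cdot h_{pp}(X,p)\,p .
\]
We shall prove that they are Lipschitz, and that $\gamma$ is positive and nondecreasing. Let $-a=-2.338\ldots$ be the largest zero of the Airy function $\Ai$, and set
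\begin{equation}\label{T1}
\B(X)=\frac a{2^{1/3}}\int_0^{T_0(x)}\Big(\frac{\nu\,\dot\gamma^2}{\gamma^5}\Big)^{1/3}\md\sigma,\qquad
T_1(x)=\min\{\B(X):\ X\text{ optimal for }x\}.
\end{equation}
Our main result holds for both \eqref{km} and \eqref{kpp}.

\begin{thm}\label{main}
For every $x\in\R^d\setminus G$,
\[
t^\pm_\eps(x)=\frac{T_0(x)}{\eps}+\frac{T_1(x)}{\eps^{1/3}}+o\big(\eps^{-1/3}\big)\qquad\text{as }\eps\to0 .
\]
\end{thm}

This includes the points where the limiting front has a corner, where rays focus, or where there are infinitely many optimal paths. The next theorem gives a uniform rate. It also shows that, at a given point, no order of delay occurs between the logarithm and the cube root.

\begin{thm}\label{rate}
\begin{itemize}
\item[(a)] For each compact subset of $\R^d\setminus G$ there is $C$ such that, on this set and for small $\eps$,
\[
-C\ln(1/\eps)\le t^\pm_\eps(x)-T_0(x)/\eps\le C\eps^{-1/3}.
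\]
\item[(b)] $T_1(x)=0$ if and only if $\gamma$ is constant along some optimal path. In this case
\[
t^\pm_\eps(x)=T_0(x)/\eps+O(\ln(1/\eps)).
\]
\end{itemize}
\end{thm}

The cube root already appears for an epidemic that starts at the center of a city.

\begin{cor}\label{radial}
Let $G=\{0\}$, let $\K$ be radial, and let $\Su$, respectively $r$, be a nonincreasing function of $|x|$. Write $h=\bar h(|x|,|p|)$. Let $c_*(\varrho)=\min_{\alpha>0}\bar h(\varrho,\alpha)/\alpha$ be attained at $\alpha_*(\varrho)$, and put $\gamma_*=\alpha_*c_*$ and $\nu_*=\alpha_*^2\,\partial_\alpha^2\bar h(\varrho,\alpha_*)$. Then
\[
T_0(x)=\int_0^{|x|}\frac{\md\varrho}{c_*},\qquad T_1(x)=\frac a{2^{1/3}}\int_0^{|x|}\Big(\frac{\nu_*(\gamma_*')^2}{c_*\gamma_*^5}\Big)^{1/3}\md\varrho,
\]
and $T_1(x)>0$ as soon as the landscape is lower at $x$ than at $0$. For \eqref{kpp} this reads
\[
t^\pm_\eps(x)=\frac1\eps\int_0^{|x|}\frac{\md\varrho}{2\sqrt r}+\frac{a}{2^{4/3}\eps^{1/3}}\int_0^{|x|}\frac{|r'|^{2/3}}{r^{3/2}}\,\md\varrho+o\big(\eps^{-1/3}\big).
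\]
\end{cor}

The mechanism is the following. In \cite{FRZ}, the leading edge behaves like a solution of the heat equation absorbed at the front, and spreads over the diffusive scale. A variation of $\gamma$ adds a linear potential whose slope is of order $\eps$. This confines the leading edge to a layer of width $\eps^{-1/3}$, and the principal eigenvalue of that layer produces \eqref{T1}.

The difficulty is to bound $u$ from above with this precision while knowing nothing about the smoothness of the limiting front. We use barriers that depend on the whole chain of infection, a deterministic form of the first moment method with a barrier. The chains are sorted into polynomially many classes. Each class receives its own barrier, built from the Lagrange multipliers of a penalized version of the problem defining $T_0$. An algebraic identity for these multipliers then gives the strong convergence that is needed to pass to the limit in $\B$. The monotone multiplier and the form of the Airy integral have their counterparts in \cite{Mal}, and the use of Airy profiles follows \cite{NRR,MZ}. The regularity argument of Section \ref{sec3} is in the spirit of state-constrained control theory \cite{Hager}.

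\begin{rmk}
We do not determine the coefficient of the logarithm in Theorem \ref{rate}(b), so the homogeneous result of \cite{FRZ} is not contained in ours. Theorem \ref{main} is a pointwise statement: we only show that $T_1$ is lower semicontinuous.
\end{rmk}

\noindent{\bf Organization of the paper.} Section \ref{sec2} reduces both models to two integral inequalities and derives comparison principles from them. Section \ref{sec3} treats the variational problem. The barriers are built in Section \ref{sec4}, and the results are deduced in Section \ref{sec5}. The letters $c,C$ stand for positive constants independent of $\eps$, and $\eps$ is always small.

\section{Framework and set-up of comparison principles}\label{sec2}

\subsubsection*{Two integral inequalities}

We use kernels $k(x;s,z)=e^{V(x;s,z)}k_0(s,z)$ with the following properties. The function $k_0\ge0$ is integrable and vanishes unless $0<s\le R$ and $|z|\le R$. Both $k_0$ and $V$ are even in $z$. The function $V$ is $C^2$ in $x$ and bounded, together with its first two $x$-derivatives. Finally, $\inf_x\iint k\,\md s\,\md z>1$. We put
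\[
\Q w(t,y)=\iint k(\eps y;s,z)\,w(t-s,y+z)\,\md s\,\md z .
\]

\begin{lem}\label{reduce}
For each model there are such a kernel, an extension of $u$ to $t\le 0$, constants $C_0,t_0$ and a space-time ball $B_0\subset\{t>t_0\}$ for which the following hold. The constants and the ball do not depend on $\eps$.
\begin{itemize}
\item[(U)] $0\le u\le C_0$, and $u=0$ for $t<-C_0$. Outside $\mathcal O=\{|t|\le C_0,\ \dist(y,G/\eps)\le C_0\}$, we have $u\le e^{C_0\eps}\Q u$.
\item[(L)] $u\ge e^{-C_0m}\Q\min(u,m)$ for $t>t_0$ and $\eps\le m\le1/C_0$. Moreover $u\ge1/C_0$ on $B_0+(0,g/\eps)$ for every $g\in G$.
\end{itemize}
The Hamiltonian is characterized by $\iint k(x;s,z)e^{p\cdot z-h(x,p)s}\md s\,\md z=1$.
\end{lem}

\begin{proof}
For \eqref{km}, take $k=\Su(x)\omega(s)\K(z)$ and $t_0=0$. Set $u(-i,y)=\rho_0(i,y)/\pi(i)$ for $0\le i<i_\dagger$, and $u=0$ at earlier times. Integration along the characteristics gives
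\begin{equation}\label{renewal}
u=\Su(\eps y)\big(1-e^{-\Q u/\Su(\eps y)}\big)\qquad\text{for }t>0 .
\end{equation}
The inequalities follow from $we^{-w}\le1-e^{-w}\le w$. The contribution of $\rho_\flat$ to $\iint\omega\K u$ is continuous in $(t,y)$, and has a positive integral in $y$ at $t=0$. This provides $B_0$.

For \eqref{kpp}, extend $u$ by $0$ to $t<0$. Let $k_0=|z|^2/(4s^2)$ on the heat ball $\{(4\pi s)^{-d/2}e^{-|z|^2/4s}\ge1\}$, and $k_0=0$ elsewhere. We use Watson's mean value inequality \cite{Watson}: if $w$ is continuous and $w_t\le\Delta w$ in the sense of distributions near the heat ball with vertex $(t,y)$, then $w(t,y)\le\iint k_0(s,z)w(t-s,y+z)$. Equality holds for solutions of the heat equation. Take $k=e^{r(x)s}k_0$ and $t_0=1$. The equality, applied to $e^{p\cdot y+|p|^2t}$, identifies $h$.

Fix $(t,y)\notin\mathcal O$. For large $C_0$, its heat ball stays away from the initial support. The inequality, applied to $e^{-(r(\eps y)+C\eps)t'}u(t',y')$, gives (U). Now let $t>1$ and $r'=r(\eps y)-Cm\ge0$. The function $\tilde u=\min(u,me^{r'(t'-t+1)})$ satisfies $\partial_{t'}\tilde u\ge\Delta\tilde u+r'\tilde u$ near the heat ball, and $\min(u,m)\le\tilde u\le u$ there. This gives the inequality in (L). Comparison with the heat equation provides $B_0$.
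\end{proof}

We fix once and for all $\gamma_1$ such that
\begin{equation}\label{gamma1}
e^{C_0}\iint k(x;s,z)e^{-\gamma_1s}\md s\,\md z\le\tfrac12\qquad\text{for all }x .
\end{equation}

\subsubsection*{The Hamiltonian and the Lagrangian}

Given $(x,p)$, put $\chi=p\cdot z-h(x,p)s$, and let $\langle\cdot\rangle$ be the mean for the probability density $ke^\chi$. Differentiation gives
\begin{equation}\label{moments}
\langle z\rangle=\langle s\rangle h_p,\qquad \big\langle(z-sh_p)\otimes(z-sh_p)\big\rangle=\langle s\rangle h_{pp}.
\end{equation}
For bounded $p$, uniformly in $x$, we have $\langle s\rangle\ge c$ and $h_{pp}\ge c\,\mathrm{Id}$, and the derivatives of $h$ of order at most two in $x$ are bounded. By evenness, $h(x,p)\ge h(x,0)\ge\gamma_0$ for some $\gamma_0>0$. Since $k_0$ is even and is a density, the steps with $e\cdot z\ge c$ have mass at least $c$ for every unit vector $e$. It follows that $h\ge c|p|$. Hence
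\begin{equation}\label{Lbounds}
L(x,0)\le-\gamma_0,\qquad L(x,v)\le0\ \text{ for }|v|\le c,\qquad L(x,v)\ge|v|-C .
\end{equation}

The supremum defining $L$ is attained whenever it is finite. Indeed, $p\cdot v-h\ge A$ means that $\iint ke^{p\cdot(z-sv)+As}\le1$. If some unit vector $e$ satisfies $e\cdot(z-sv)\le0$ almost everywhere on $\{k_0>0\}$, the integral tends to $0$ as $p\to\infty$ along $e$, and $L=\infty$. Otherwise the integral tends to infinity with $|p|$, and the supremum is attained. So $\{L<\infty\}$ is the open image of $(x,p)\mapsto(x,h_p)$. On this set $L$ is $C^2$, with $L_v=p$ and $L_x=-h_x$. We write
\[
\Lambda(x,p)=p\cdot h_p-h=L(x,h_p),\qquad\text{so that}\qquad p\cdot\Lambda_p=p\cdot h_{pp}p .
\]
Thus $\Lambda(x,0)\le-\gamma_0$, and $\Lambda$ increases strictly along rays in $p$. For $x$ in a compact set, $\{L\le0\}$ is a compact subset of $\{L<\infty\}$. Hence $p$ is bounded on $\{\Lambda\le0\}$, and $|p|\ge c$ on $\{\Lambda=0\}$.

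\subsubsection*{Comparison from below}

\begin{lem}\label{below}
\begin{itemize}
\item[(a)] Let $\eps\le m\le1/C_0$ and $t_0\le t_1<t_2$. Suppose that $0\le\underline u\le m$, that $\underline u\le u$ for $t_1-R\le t\le t_1$, and that $\underline u\le e^{-C_0m}\Q\underline u$ for $t_1<t\le t_2$. Then $\underline u\le u$ for $t_1<t\le t_2$.
\item[(b)] Suppose that $m\le\eps$ and that $u\ge m$ on a ball of radius $c$ contained in $\{t>t_0\}$, with center $(t_1,y_1)$. For each $\varrho$ there are $c',C'>0$, depending only on $c$ and $\varrho$, such that $u\ge c'm$ on the ball of radius $\varrho$ with center $(t_1+C',y_1)$.
\item[(c)] There is $m_0>0$ with the following property. If the hypothesis of (b) holds with $m=c\eps$, then for each $\varrho$ we have $u\ge m_0$ for $|y-y_1|\le\varrho$ and $t\ge t_1+C\ln(1/\eps)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The function $w=(\underline u-u)_+$ satisfies $w\le\Q w$ for $t_1<t\le t_2$. By \eqref{gamma1}, $\sup e^{-\gamma_1t}w\le\frac12\sup e^{-\gamma_1t}w$, so $w=0$.

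(b) Let $k_1=\min(k_0,1)$. The convolution power $k_1^{*2}$ is continuous, nontrivial and even in $z$. So $k_1^{*4}$ is positive on a ball of some radius $\varrho_1$ with center $(s_1,0)$. Then $k_1^{*4n}$ is positive on the ball of radius $n\varrho_1$ with center $(ns_1,0)$. Apply (L) $4n$ times, with $n$ large.

(c) Choose $m_0\le 1/C_0$ and $\gamma_2>0$ so small that $e^{-C_0m_0}\iint ke^{-\gamma_2s}\ge1+c$. Let $\varphi=(1-|y-y_0|^2/\varrho_0^2)_+$. For large $\varrho_0$,
\[
e^{-C_0m_0}\iint k(\eps y;s,z)e^{-\gamma_2s}\varphi(y+z)\,\md s\,\md z\ge\varphi(y).
\]
Indeed, where $\varphi\ge\varrho_0^{-3/2}$, evenness bounds the left side below by $(1+c)(\varphi-R^2/\varrho_0^2)$. Where $0<\varphi<\varrho_0^{-3/2}$, the steps directed towards $y_0$ contribute at least $c/\varrho_0$. By (b), we can apply (a) to $\min(m_0,c''\eps e^{\gamma_2(t-t_1)})\varphi$ from a time $t_1+C'$ on, for each $y_0$ with $|y_0-y_1|\le\varrho$.
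\end{proof}

\subsubsection*{Comparison from above}

Fix a starting point $y_0$ and a horizon $\bar\sigma$. A \emph{chain} is a finite, possibly empty, sequence $\mathbf c=((s_1,z_1),\dots,(s_n,z_n))$ of steps in $\{k_0>0\}$. We put
\[
y_j=y_0+z_1+\dots+z_j,\qquad \sigma_j=\eps(s_1+\dots+s_j).
\]
We call $\sigma_n$ the duration of the chain, and denote by $Y$ the polygonal path with $Y(\sigma_j)=\eps y_j$. Only chains of duration at most $\bar\sigma$ will matter, and the barriers constructed below are set to $0$ on longer chains.

\begin{defi}
A \emph{barrier} is a measurable function $F\ge0$ on chains such that
\begin{equation}\label{barrier}
e^{C_0\eps}\iint k(\eps y_n;s,z)F(\mathbf c,(s,z))\,\md s\,\md z\le F(\mathbf c)\qquad\text{whenever }F(\mathbf c)<1 .
\end{equation}
It \emph{cuts} a chain if $F\ge1$ on some initial segment of that chain, possibly the whole chain. The \emph{capacity} $\capa\mathcal E$ of a set of chains is the infimum of $F(\emptyset)$ over the barriers that cut every chain of $\mathcal E$.
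\end{defi}

A sum of barriers is a barrier, so the capacity is subadditive.

\begin{prop}\label{above}
If $\mathcal E$ contains all chains with $(t-\sigma_n/\eps,y_n)\in\mathcal O$, then $u(t,y_0)\le C_0\capa\mathcal E$.
\end{prop}

\begin{proof}
Let $F$ cut $\mathcal E$. Put $w(\mathbf c)=(u(t-\sigma_n/\eps,y_n)-C_0F(\mathbf c))_+$ if $\mathbf c$ is not cut, and $w(\mathbf c)=0$ otherwise. A chain that is not cut ends outside $\mathcal O$. If one of its one-step extensions is cut, then $u\le C_0F$ on that extension. So (U) and \eqref{barrier} give
\[
w(\mathbf c)\le e^{C_0\eps}\iint k(\eps y_n;s,z)\,w(\mathbf c,(s,z))\,\md s\,\md z .
\]
The function $e^{\gamma_1\sigma_n/\eps}w$ is bounded, because $u=0$ at times less than $-C_0$. By \eqref{gamma1}, its supremum is at most half of itself. Hence $w=0$, and $u(t,y_0)\le C_0F(\emptyset)$.
\end{proof}

Here is the basic family of barriers. Let $\theta$ be a nonincreasing function on $[0,\bar\sigma]$ with $1/C_1\le\theta\le C_1$ and $|\dot\theta|\le C_1$. Let $q_j$ be vectors that depend only on the first $j$ steps, with $|q_j|\le C_1$. Set
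\begin{equation}\label{Sigma}
p_j=\frac{q_j}{\theta(\sigma_j)},\qquad \chi_{j+1}=p_j\cdot z_{j+1}-h(\eps y_j,p_j)s_{j+1},\qquad \Sigma_n=\sum_{j<n}\theta(\sigma_j)\chi_{j+1}.
\end{equation}
If $q_j=q(\sigma_j)$ for a function $q$ of bounded variation, a step by step comparison gives
\begin{equation}\label{riemann}
\eps\Sigma_n=\int_0^{\sigma_n}\big(q\cdot\dot Y-\theta h(Y,q/\theta)\big)\md\sigma+O(\eps).
\end{equation}
The constant depends only on $C_1$, $\bar\sigma$ and the variation of $q$, and not on the number of steps.

\begin{lem}\label{basic}
For $A>0$, the chains with $\Sigma_n\ge A$ have capacity at most $Ce^{-A/C_1}$, where $C$ depends only on $C_1$ and $\bar\sigma$. The chains with at least $\eps^{-2}$ steps have capacity $o(1)$.
\end{lem}

\begin{proof}
Put $D_n=(A-\Sigma_n)/\theta(\sigma_n)$ and $F=e^{C_2(\bar\sigma-\sigma_n)-D_n}$. If $F<1$, then $D_n>0$, and the monotonicity of $\theta$ gives
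\[
D_{n+1}=\frac{\theta(\sigma_n)}{\theta(\sigma_{n+1})}(D_n-\chi_{n+1})\ge D_n-\chi_{n+1}-C\eps .
\]
The left side of \eqref{barrier} is therefore at most $e^{C\eps}\langle e^{-C_2\eps s}\rangle F$. This is at most $F$ if $C_2$ is large. For the second assertion, use $F=2^{n-\eps^{-2}}e^{\gamma_1(\bar\sigma-\sigma_n)/\eps}$ and \eqref{gamma1}.
\end{proof}

\section{Optimal paths and their stability}\label{sec3}

By \eqref{Lbounds}, an admissible path remains admissible when a slow straight segment is added at either end. So $T_0$ is finite and Lipschitz. An admissible path of duration $T$ has length at most $CT$, so $T_0>0$ outside $G$.

Let $\mathcal P$ be the countable set of $\R^d$-valued step functions on $[0,\infty)$ with rational values and finitely many rational jump points. In the next lemma, paths are continued by their final value.

\begin{lem}\label{compact}
Let $Y_n$ be absolutely continuous paths of durations $S_n\to S$, with $Y_n(0)\to x$. Assume that
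\[
\limsup_{n\to\infty}\ \sup_{\sigma\le S_n}\int_0^\sigma\big(p\cdot\dot Y_n-h(Y_n,p)\big)\le0\qquad\text{for every }p\in\mathcal P .
\]
Then a subsequence converges uniformly to an admissible path of duration $S$.
\end{lem}

\begin{proof}
Let $K\in\mathbb N$, and take $p$ equal to $\pm K$ times a coordinate vector on $[\sigma',\infty)$, and to $0$ before. For large $n$ we get $K|Y_n(\sigma)-Y_n(\sigma')|\le C+C_K(\sigma-\sigma')$ for all $\sigma\ge\sigma'$. Letting $\sigma'$ range over a fine grid gives equicontinuity.

A limit $X$ satisfies $\int_0^\sigma p\cdot\md X\le\int_0^\sigma h(X,p)$ for all step functions $p$. Taking $|p|=K$ on a finite union of intervals, and $p=0$ elsewhere, shows that $X$ is absolutely continuous. The inequality then extends to bounded measurable $p$. Maximize pointwise over $|p|\le K$ and let $K\to\infty$ to obtain \eqref{adm}.
\end{proof}

Admissible paths satisfy the hypothesis of this lemma, so optimal paths exist.

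\subsubsection*{A penalized problem}

Fix $x\notin G$ and an integer $J\ge1$. Set
\[
\bar\sigma=T_0(x)+1,\qquad\delta=\frac{T_0(x)}{J+1},\qquad M=\delta^{-1/2},\qquad A_j(X)=\frac1\delta\int_{(j-1)\delta}^{j\delta}X\quad(1\le j\le J).
\]
Given $x'$ close to $x$, $g\in G$ and $\mathbf b=(b_1,\dots,b_J)\in(\R^d)^J$, we minimize
\begin{equation}\label{pen}
T+\Xi(X),\qquad \Xi(X)=\frac M2\sum_{j=1}^J|A_j(X)-b_j|^2,
\end{equation}
over admissible paths from $x'$ to $g$, with free duration $T$. Note that $T\ge T_0(x')>J\delta$. Minimizers exist by Lemma \ref{compact}. The gradient of $\Xi$ at a minimizer $X$ is the step function $\lambda$ given by
\[
\lambda=\frac M\delta\big(A_j(X)-b_j\big)\ \text{ on }((j-1)\delta,j\delta),\qquad\lambda=0\ \text{ after }J\delta .
\]
Optimal paths are included in what follows by taking $\Xi=0$ and $\lambda=0$.

\begin{prop}\label{reg}
There is $\lambda_0>0$ with the following property. Let $X$ be a minimizer with $T\le\bar\sigma$ and $\|\lambda\|_\infty\le\lambda_0$. Then there are Lipschitz functions $p$ and $\theta$, with $c\le\theta\le C$, such that $q=\theta p$ and $\kappa=-\dot\theta/\theta$ satisfy almost everywhere
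\begin{gather}
\dot X=h_p(X,p),\qquad \dot q=-\theta h_x(X,p)+\lambda,\qquad \theta h(X,p)=1-\int_\sigma^T\lambda\cdot\dot X,\label{EL}\\
\kappa\ge0,\qquad\kappa E=0,\qquad\kappa\Lambda(X,p)=0,\qquad E(T)=0,\label{slack}\\
\nu\kappa^2=\kappa\big[\Lambda_p\cdot(h_x-\lambda/\theta)-\Lambda_x\cdot h_p\big],\qquad\text{where }\nu=p\cdot h_{pp}p .\label{quad}
\end{gather}
The number $\lambda_0$, and the sup and Lipschitz bounds of $X,p,\theta$, are independent of $J$, $\mathbf b$, $g$, and locally uniform in $x$.
\end{prop}

\begin{proof}
The path has bounded length and stays in a fixed compact set. The functions $p=L_v(X,\dot X)$ and $\gamma=h(X,p)$ are defined almost everywhere. A change of time that moves each instant by at most $e$ changes $X$ by at most $Ce$ in $L^1$. We choose $\lambda_0$ so that it changes $\Xi$ by at most $e/4$ when $e$ is small, and so that $\int|\lambda||\dot X|\le\frac12$.

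We shall run the path with a time density $1+\epsilon\varrho$. This replaces $L(X,\dot X)$ by $(1+\epsilon\varrho)L(X,\dot X/(1+\epsilon\varrho))$, whose derivative at $\epsilon=0$ is $-\gamma\varrho$.

\step{Step 1.} \emph{$p$ is bounded.} Let $\Gamma$ bound $h$ on $\{\Lambda\le0\}$ over our compact set. Suppose that $\gamma>4\Gamma$ on a set of positive measure. There $\dot E<0$, and hence $E>0$, almost everywhere. Pick a compact subset $U$ of positive measure, on which $p$ is bounded, inside one component of $\{E>0\}$. Since $E$ vanishes at the left end of this component, the component contains, to the left of $U$, a compact set $U'$ of positive measure where $L<0$. On $U'$ we have $\gamma\le\Gamma$.

Take $\varrho=\mathbf 1_U/(2|U|)-\mathbf 1_{U'}/|U'|$. The reserve is unchanged before $U'$. It changes by $O(\epsilon)$ on the convex hull of $U'\cup U$, where it is bounded below. After $U$ it increases by at least $\epsilon\Gamma+O(\epsilon^2)$. So the new path is admissible for small $\epsilon>0$. Its duration is $T-\epsilon/2$, while $\Xi$ grows by at most $\epsilon/4$. This contradicts minimality. Thus $\gamma\le4\Gamma$, and $p$ is bounded.

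\step{Step 2.} \emph{The multiplier.} Let $\varphi$ be Lipschitz and vanish at $0$ and $T$, and let $\varrho\in L^\infty$. Run $X+\epsilon\varphi$ with the time density $1+\epsilon\varrho$. By Step 1, the reserve and the cost \eqref{pen} have the first variations
\[
E'(\sigma)=\int_0^\sigma(\gamma\varrho+h_x\cdot\varphi-p\cdot\dot\varphi),\qquad
I'=\int_0^T\varrho+\int_0^T\lambda\cdot\Big(\varphi-\dot X\int_0^\sigma\varrho\Big),
\]
the first one uniformly in $\sigma$. If the new reserve has minimum $-e$, we restore admissibility by resting at $x'$ for a time $e/\gamma_0$ before leaving. This costs at most $2e/\gamma_0+o(\epsilon)$. By minimality, $I'+\frac2{\gamma_0}\max_{\{E=0\}}(-E')\ge0$. Changing the sign of $(\varphi,\varrho)$ gives $I'\le\frac2{\gamma_0}\max_{\{E=0\}}E'$.

By the Hahn-Banach theorem, there is a nonnegative measure $\mathfrak m$ on $\{E=0\}$ such that $I'=\int E'\md\mathfrak m$ for all $(\varphi,\varrho)$. With $\theta(\sigma)=\mathfrak m((\sigma,T])$, this identity is \eqref{EL}. In particular $q=\theta p$ has a Lipschitz representative, and $\frac12\le\theta\gamma\le\frac32$. So $c\le\theta\le C$ on $(0,T)$. Therefore $\mathfrak m$ has an atom at $T$, and $E(T)=0$.

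\step{Step 3.} \emph{Regularity.} The function $\dot E=-\Lambda(X,q/\theta)$ has one-sided limits. Let $\sigma\in(0,T)$ be a zero of $E$. As it is a minimum of $E$, we have $\Lambda(\sigma^-)\ge0\ge\Lambda(\sigma^+)$. But $\theta(\sigma^+)\le\theta(\sigma^-)$, and $\Lambda$ increases strictly along rays. So $\theta$ is continuous at $\sigma$, and $\Lambda=0$ there.

Thus $\theta=\Theta(X,q)$ at the interior zeros of $E$, where $\Theta$ is defined by $\Lambda(x,q/\Theta)=0$. The function $\Theta$ is locally Lipschitz, by the implicit function theorem and its homogeneity in $q$. Away from the zeros of $E$, the function $\theta$ is locally constant. Its increment over a compact subinterval of $(0,T)$ is therefore either $0$, or the increment of $\Theta(X,q)$ between the first and last zeros of $E$ in that subinterval. So $\theta$ and $p$ are Lipschitz. We extend them continuously to the endpoints, and \eqref{slack} follows.

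Finally, $\dot p=-h_x+\kappa p+\lambda/\theta$, and $\frac{\md}{\md\sigma}\Lambda(X,p)=0$ almost everywhere on $\{\Lambda=0\}$. Multiplying the latter identity by $\kappa$ gives \eqref{quad}.
\end{proof}

We continue $(X,p,\theta)$ up to $\bar\sigma$ by solving \eqref{EL} with $\theta$ constant and $\lambda=0$. The bounds persist because $h$ is conserved. We define
\[
\B(X)=a\int_0^T\theta\,(\nu\kappa^2/2)^{1/3}\md\sigma .
\]
For an optimal path, $\theta=1/\gamma$ and $\kappa=\dot\gamma/\gamma$, so this agrees with \eqref{T1}. Note that $\nu\ge c$ almost everywhere on $\{\kappa>0\}$, by \eqref{slack}.

\begin{prop}\label{stab}
Fix $x$, $J$ and an optimal path $X^\circ$ for $x$. Let $X_n$, of duration $T^{(n)}$, minimize \eqref{pen} for data
\[
x_n'\to x,\qquad g_n\to X^\circ(T_0(x)),\qquad\mathbf b_n\to(A_j(X^\circ))_j .
\]
Then $T^{(n)}\to T_0(x)$ and $\|\lambda_n\|_\infty\to0$. Along a subsequence, $(X_n,p_n,\theta_n)$ converges uniformly, and $\kappa_n$ converges strongly in $L^2$, to the corresponding functions of some optimal path $X$ for $x$. In particular $\B(X_n)\to\B(X)$. The same conclusions hold if the $X_n$ are optimal paths for points $x'_n\to x$.
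\end{prop}

\begin{proof}
Adding short slow segments to $X^\circ$ shows that the minimal cost is at most $T_0(x)+o(1)$. Since $T^{(n)}\ge T_0(x_n')\to T_0(x)$, we get $T^{(n)}\to T_0(x)$ and $\Xi(X_n)\to0$. Hence $\lambda_n\to0$.

By Proposition \ref{reg}, a subsequence of $(X_n,p_n,\theta_n)$ converges uniformly. The limit satisfies $\dot X=h_p(X,p)$ and $\theta h=1$, and $X$ is optimal. Also $\kappa_n=-\frac{\md}{\md\sigma}\ln\theta_n$ converges weakly to $\kappa$. The right side of \eqref{quad} is \emph{linear} in $\kappa_n$, with uniformly convergent coefficients, and the limit path satisfies \eqref{quad} as well. Hence $\int\nu_n\kappa_n^2\to\int\nu\kappa^2$. With the weak convergence, this gives $\int\nu(\kappa_n-\kappa)^2\to0$. For large $n$, both $\kappa_n$ and $\kappa$ vanish almost everywhere on the set where $\nu$ is small. The convergence is therefore strong.
\end{proof}

In particular, the minimum in \eqref{T1} is attained, and $T_1$ is lower semicontinuous.

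\section{Construction of the upper and lower barriers}\label{sec4}

The barriers are built from two approximations of the Airy eigenfunction.

\begin{lem}\label{airy}
For each $\eta\in(0,1)$ there are $R_0>0$ and smooth functions $\phi^\pm$, bounded with all their derivatives, with the following properties.
\begin{itemize}
\item[(a)] $\phi^+:\R\to[1,\infty)$, and $(\phi^+)''+(a-\eta-\min(\xi,R_0))\phi^+\le-1$ for $\xi\ge0$.
\item[(b)] $\phi^-$ is defined for $w=(\xi,w')\in\R\times\R^{d-1}$ and depends only on $\xi$ and $|w'|$. It is positive somewhere. The set $\{\phi^-\ge0\}$ is a compact subset of $\{0<\xi<R_0\}$, on which $\Delta\phi^-+(a+\eta-\xi)\phi^-\ge c>0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) For $\xi\ge0$ take $\phi^+=1+K\Ai(\xi-a+\eta/2)$, and extend it to $\xi<0$. The expression in (a) equals
\[
K\Ai(\xi-a+\eta/2)\,\big[(\xi-R_0)_+-\eta/2\big]+a-\eta-\min(\xi,R_0).
\]
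Choose $K$ so large that this is at most $-1$ on $[0,a+2]$ whenever $R_0\ge a+2$. Then choose $R_0$ so large that $K\Ai(\xi-a+\eta/2)(\xi-R_0)_+\le1$. Any larger $R_0$ also works.

(b) Let $\Phi=\Ai(\xi-a)^{1+\epsilon}e^{-\epsilon|w'|^2}$ for $\xi>0$, and $\Phi=0$ otherwise. For $\xi>0$ we have $\Delta\Phi+(a+\eta-\xi)\Phi=U\Phi$, where
\[
U=\eta-\epsilon(a+2d-2)+\epsilon\xi+\epsilon(1+\epsilon)\Big(\frac{\Ai'(\xi-a)}{\Ai(\xi-a)}\Big)^2+4\epsilon^2|w'|^2 .
\]
Fix $\epsilon$ so small that $U\ge\eta/2$. Note that $U\to\infty$ as $\Phi\to0$. Hence, for small $\epsilon'>0$, we have $U\Phi\ge2\epsilon'(a+\eta)$ on $\{\Phi\ge\epsilon'\}$. Take $\phi^-=\Upsilon(\Phi)-\epsilon'$, where $\Upsilon$ is smooth and nondecreasing, vanishes near $0$, and is the identity on $[\epsilon'/2,\infty)$.
\end{proof}

\subsection{The upper barrier}

Let $x_\eps\to x\notin G$. Chains start from $y_0=x_\eps/\eps$, and $\bar\sigma=T_0(x)+1$. Given a number $\Delta_\eps$, let $\mathcal H$ be the set of chains such that
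\[
\sigma_n\le T_0(x_\eps)+\Delta_\eps,\qquad \dist(Y(\sigma_n),G)\le C_0\eps .
\]

\begin{prop}\label{upper}
We have $\capa\mathcal H\to0$ in each of the following cases:
\begin{itemize}
\item[(a)] $\Delta_\eps=-K\eps\ln(1/\eps)$, where $K$ is large enough, depending on $x$;
\item[(b)] $\Delta_\eps=(T_1(x)-\eta_0)\eps^{2/3}$, where $\eta_0>0$ is arbitrary.
\end{itemize}
\end{prop}

\begin{proof}
The integer $J$ will be chosen large and then fixed. Constants without a subscript do not depend on $J$. The terms $o(1)$ may depend on $J$, but they are uniform over the chains under consideration.

\step{Step 1.} \emph{Reduction to chains that are close to an optimal path.} Enumerate $\mathcal P$. For each $p\in\mathcal P$, apply Lemma \ref{basic} and \eqref{riemann} with $\theta=1$ and $q=p$. The chains for which
\[
\int_0^\sigma\big(p\cdot\dot Y-h(Y,p)\big)>\sqrt\eps\qquad\text{for some }\sigma\le\sigma_n
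\]
have capacity $o(1)$. We discard these chains for the first $n_\eps$ elements of $\mathcal P$, where $n_\eps\to\infty$ so slowly that the total capacity is still $o(1)$. We also discard the chains with at least $\eps^{-2}$ steps.

Let $\mathcal H'$ be what remains of $\mathcal H$. By Lemma \ref{compact} and the definition of $T_0$, every chain in $\mathcal H'$ has duration $T_0(x)+o(1)$, and is at uniform distance $o(1)$ from an optimal path for $x$.

\step{Step 2.} \emph{The classes.} To a chain in $\mathcal H'$ we assign points $b_j\in\eps\mathbb Z^d$ nearest to $A_j(Y)$, and a point $g$ nearest to $Y(\sigma_n)$ in a fixed maximal $\eps$-separated subset of $G$. The pair $(\mathbf b,g)$ is its \emph{class}. There are at most $\eps^{-C_J}$ classes.

For each class, choose a minimizer $X$ of \eqref{pen} from $x_\eps$ to $g$, with duration $T$ and associated functions $p,\theta,q,\kappa$. By Step 1, Proposition \ref{stab} applies to every sequence of classes with $\eps\to0$. So Proposition \ref{reg} holds for all these minimizers when $\eps$ is small. Moreover, uniformly over the classes,
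\begin{equation}\label{classes}
T_0(x_\eps)\le T\le T_0(x)+o(1),\qquad \B(X)\ge T_1(x)-o(1),
\end{equation}
and $\kappa$ is at $L^1$ distance $o(1)$ from a fixed compact subset of $L^1(0,\bar\sigma)$.

\step{Step 3.} \emph{A lower bound for $\Sigma_n$.} Consider a chain in $\mathcal H'$ and the minimizer of its class. Write $S=\sigma_n$, $Z=Y-X$ and $\|Z\|=\sup_{[0,S]}|Z|$. Define $\Sigma_n$ by \eqref{Sigma} with $q_j=q(\sigma_j)$. We expand $h(Y,p)$ around $X$ in \eqref{riemann}, integrate by parts, and use \eqref{EL}. This gives
\[
\eps\Sigma_n=\int_0^S\theta L(X,\dot X)+q(S)\cdot Z(S)-\int_0^S\lambda\cdot Z+O(\|Z\|^2+\eps).
\]
By \eqref{slack}, $\int_0^T\theta L=-\int_0^T\theta\dot E=0$. Also $Z(S)=X(T)-X(S)+O(\eps)$, and $\theta h=1$ after $J\delta$. So the sum of the first two terms is
\[
\int_S^T\big(q(S)\cdot\dot X-\theta L\big)+O(\eps)=T-S+O(|T-S|^2+\eps).
\]
Here $T-S=o(1)$, $T-S\ge-\Delta_\eps$ and $\Delta_\eps^2\le\eps$. The last expression is therefore at least $-\Delta_\eps-C\eps$. Next, $b_j-A_j(X)=A_j(Z)+O(\eps)$, so that $-\int\lambda\cdot Z\ge\frac M2\sum|A_j(Z)|^2-C_J\eps^2$. We obtain
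\begin{equation}\label{key1}
\eps\Sigma_n\ge-\Delta_\eps+\frac M2\sum_{j=1}^J|A_j(Z)|^2-C\|Z\|^2-C\eps .
\end{equation}

\step{Step 4.} \emph{Absorbing the quadratic error.} Choose $n_1\le n_2\le n$ with $\sigma_{n_2}-\sigma_{n_1}\le3\delta$ so that $w=Z(\sigma_{n_2})-Z(\sigma_{n_1})$ has maximal norm. Then
\[
\|Z\|\le\max_j|A_j(Z)|+|w|+C\eps .
\]
By Step 1 and the Lipschitz bounds, $|w|\le C\delta+o(1)$. Let $\varpi\in\eps\mathbb Z^d$ be nearest to $Mw$. As $M=\delta^{-1/2}$, we have $|\varpi|\le1$ if $J$ is large.

Let $\Sigma'_n$ be the sum \eqref{Sigma} for the same $\theta$ and for $q_j=q(\sigma_j)+\varpi\mathbf 1_{\{n_1\le j<n_2\}}$. Taylor's formula and $\dot X=h_p(X,p)$ give
\[
\eps(\Sigma'_n-\Sigma_n)\ge\varpi\cdot w-C\delta\big(|\varpi|^2+\|Z\|^2\big)-C\eps\ge M|w|^2-C\|Z\|^2-C\eps .
\]
Adding \eqref{key1}, we find for large $J$ that
\begin{equation}\label{key2}
\eps\Sigma'_n\ge-\Delta_\eps+\frac M{12}\|Z\|^2-C\eps .
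\end{equation}
The sum $\Sigma'_n$ is specified by the class, by $\varpi$, and by $n_1,n_2\le\eps^{-2}$. There are at most $\eps^{-C_J}$ choices, and Lemma \ref{basic} applies to each fixed choice with the same $C_1$. In case (a), \eqref{key2} therefore gives $\capa\mathcal H'\le\eps^{-C_J}\eps^{K/C_1}$. This tends to $0$ if $K$ is large, and (a) is proved.

\step{Step 5.} \emph{The Airy barrier.} We claim that there is $C_3$ with the following property. For every $\eta\in(0,1)$ there is $\eta_1\in(0,\eta)$, independent of $J$, such that in each class the chains of $\mathcal H'$ with
\begin{equation}\label{claim}
\|Z\|\le\eta_1\eps^{1/3},\qquad \eps^{1/3}\Sigma_n\ge-T_1(x)+C_3\eta^{2/3}
\end{equation}
have capacity at most $\exp(-c\eta\eps^{-1/3})$.

Divide $[0,\bar\sigma]$ into consecutive intervals $I_1,\dots,I_{j_*}$ of equal length, between $N\eps^{1/3}$ and $2N\eps^{1/3}$. The constant $N$ will depend only on $\eta$. Let $\kappa_j$ be the mean of $\kappa$ on $I_j$. By the compactness in Step 2, there are positive numbers $\vartheta_\eps\to0$ such that $\sum_j\int_{I_j}|\kappa-\kappa_j|\le\vartheta_\eps^2$ for all classes. Call $I_j$ \emph{good} if
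\[
\kappa_j\ge\eta\qquad\text{and}\qquad\int_{I_j}|\kappa-\kappa_j|\le\vartheta_\eps|I_j| .
\]
The intervals that fail the second condition have total length at most $\vartheta_\eps$. In a good interval, $\{\kappa=0\}$ has measure $o(\eps^{1/3})$. Since $\Lambda(X,p)$ is Lipschitz and vanishes almost everywhere on $\{\kappa>0\}$,
\begin{equation}\label{drift}
\Lambda(X,p)=o(\eps^{1/3})\qquad\text{on good intervals.}
\end{equation}
On a good $I_j$, let $\nu_j\ge c$ be a value of $\nu$, and set
\[
\beta_j=(2\kappa_j/\nu_j)^{1/3},\qquad \mathsf e(\sigma)=\beta_j^{-1}\big[(a-\eta)\kappa_j-R_0|\kappa(\sigma)-\kappa_j|\big].
\]
Set $\mathsf e=0$ on the other intervals. We have $\kappa_j/\beta_j=\beta_j^2\nu_j/2=(\nu_j\kappa_j^2/2)^{1/3}$. So \eqref{classes} gives, for chains in $\mathcal H'$,
\begin{equation}\label{gain}
\int_0^{\sigma_n}\theta\mathsf e\ge T_1(x)-C\eta^{2/3}-o(1).
\end{equation}

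For an arbitrary chain, with $\Sigma_n$ built from the present $\theta$ and $q$, define $D_n$ by
\[
\theta(\sigma_n)D_n=\eta\eps^{-1/3}-\Sigma_n-\eps^{-1/3}\int_0^{\sigma_n}\theta\mathsf e .
\]
Let $\phi_j(D)=\phi^+(\beta_j\eps^{1/3}D)$ if $I_j$ is good, and $\phi_j=1$ otherwise. With $H=2\sup\phi^+$, put
\[
F=H^{j_*-j}\,e^{C_2(\bar\sigma-\sigma_n)-D_n}\,\phi_j(D_n)\qquad\text{when }\sigma_n\in I_j .
\]
We reset $F$ to $0$ as soon as some vertex of the chain has $|Z|>\eta_1\eps^{1/3}$. By \eqref{gain}, the chains of $\mathcal H'$ satisfying \eqref{claim} have $D_n\le0$ if $C_3$ is large. They are therefore cut. Since $j_*\le\bar\sigma\eps^{-1/3}/N$, we have $F(\emptyset)\le\exp(-c\eta\eps^{-1/3})$ if $N$ is large.

It remains to check \eqref{barrier} when $0<F<1$. In this case $D:=D_n>0$. Write $\chi=\chi_{n+1}$. Since $\theta(\sigma_n)/\theta(\sigma_{n+1})\ge1+\int_{\sigma_n}^{\sigma_{n+1}}\kappa$,
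\begin{equation}\label{Dstep}
D_{n+1}\ge D-\chi+\int_{\sigma_n}^{\sigma_{n+1}}\big(\kappa D-\eps^{-1/3}\mathsf e\big)-C_\eta\eps .
\end{equation}
If the step leaves $I_j$, then $D_{n+1}\ge D-\chi-o(1)$, and $F$ loses a factor $H$. The bounds obtained below for steps that stay in $I_j$ then hold a fortiori. If $I_j$ is not good, we conclude as in Lemma \ref{basic}, for large $C_2$.

Let $I_j$ be good, and put
\[
\xi=\beta_j\eps^{1/3}D,\qquad U=\frac{\kappa_j}{\beta_j}\big(a-\eta-\min(\xi,R_0)\big).
\]
By the definition of $\mathsf e$, the integrand in \eqref{Dstep} is at least $-\eps^{-1/3}U$. Hence $D_{n+1}\ge D-\chi-\eps^{2/3}sU-C_\eta\eps$. The function $D\mapsto e^{-D}\phi_j(D)$ is decreasing for small $\eps$. So it suffices to prove that
\begin{equation}\label{goal}
\Big\langle e^{\eps^{2/3}sU+O(\eps)}\,\phi^+\big(\xi-\beta_j\eps^{1/3}\chi+O(\eps)\big)\Big\rangle\le\phi^+(\xi),
\end{equation}
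where the mean is taken at $(\eps y_n,p(\sigma_n))$ and the errors depend on $\eta$. By \eqref{moments}, \eqref{drift} and $|Z|\le\eta_1\eps^{1/3}$,
\[
|\langle\chi\rangle|=\langle s\rangle\,|\Lambda(\eps y_n,p)|\le(C\eta_1+o(1))\eps^{1/3},\qquad\langle\chi^2\rangle=\langle s\rangle(\nu_j+o(1)).
\]
By Taylor's formula, the left side of \eqref{goal} is at most
\[
\phi^++\eps^{2/3}\langle s\rangle\Big\{\frac{\kappa_j}{\beta_j}\Big[(\phi^+)''+\big(a-\eta-\min(\xi,R_0)\big)\phi^+\Big]+C_\eta\eta_1+o(1)\Big\}.
\]
The square bracket is at most $-1$ by Lemma \ref{airy}(a), and $\kappa_j/\beta_j\ge c\eta^{2/3}$. So \eqref{goal} holds if $\eta_1$ is small in terms of $\eta$. This proves the claim.

\step{Conclusion.} In case (b), first choose $\eta$ small in terms of $\eta_0$, and take the corresponding $\eta_1$. By \eqref{key1}, every chain in $\mathcal H'$ with $\|Z\|\le\eta_1\eps^{1/3}$ satisfies \eqref{claim}. Then choose $J$ so large that $M\eta_1^2/12\ge T_1(x)+2$. By \eqref{key2}, the other chains in $\mathcal H'$ have $\Sigma'_n\ge\eps^{-1/3}$. Step 5 and Lemma \ref{basic} give $\capa\mathcal H'\le\eps^{-C_J}\exp(-c\eta\eps^{-1/3})\to0$.
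\end{proof}

\subsection{The lower barrier}

We follow a single optimal path, and slow it down just enough to pay for the Airy eigenvalue.

\begin{prop}\label{lower}
Let $X$ be an optimal path for $x\notin G$. Then $u\ge c\eps$ on a ball of radius $c$ in $\{t>t_0\}$, whose center is within distance $C$ of $(T_0(x)/\eps+d_\eps,\,x/\eps)$. We may arrange any one of the following:
\begin{itemize}
\item[(a)] $d_\eps\le(\B(X)+\eta_0)\eps^{-1/3}$, for a given $\eta_0>0$;
\item[(b)] $d_\eps\le C\ln(1/\eps)$, provided that $\kappa\equiv0$;
\item[(c)] $d_\eps\le C\eps^{-1/3}$, with all constants locally uniform in $x$.
\end{itemize}
\end{prop}

\begin{proof}
Since $p$ is Lipschitz and $\Lambda(\cdot,0)\le-\gamma_0$, we can divide $[0,T_0(x)]$ into finitely many closed intervals of two kinds. On those of the first kind, $|p|\ge c$. On those of the second kind, $\Lambda(X,p)\le-c$, so that $\dot E\ge c$ and $\kappa=0$. We construct a subsolution for each such interval $I=[\sigma_-,\sigma_+]$.

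\step{Step 1.} \emph{Definition of the subsolution.} Let $\hat p=p$ if $I$ is of the first kind, and let $\hat p$ be a fixed unit vector otherwise. Write $h_{pp}$ for $h_{pp}(X,p)$, and put $\hat\nu=\hat p\cdot h_{pp}\hat p$. Fix $\eta\in(0,1)$ and a Lipschitz function $\tilde\kappa\ge\eta$, and set
\[
\beta=(2\tilde\kappa/\hat\nu)^{1/3},\qquad \mathsf e=\beta^{-1}\big[(a+\eta)\tilde\kappa+R_0(\kappa-\tilde\kappa)_+\big].
\]
For $\zeta\in\R^d$ let $w=\beta\sqrt{\hat\nu}\,h_{pp}^{-1/2}\zeta$. The component of $w$ along the unit vector $-h_{pp}^{1/2}\hat p/\sqrt{\hat\nu}$ is $\xi=-\beta\hat p\cdot\zeta$. Let $w'$ be the orthogonal component, and put $\phi(\sigma,\zeta)=\phi^-(\xi,w')$. This function is smooth in $\zeta$ and Lipschitz in $\sigma$. On $\{\phi\ge0\}$, the variable $\zeta$ is bounded, $0<\xi<R_0$, and Lemma \ref{airy}(b) gives
\begin{equation}\label{strict}
\tfrac12\operatorname{tr}(h_{pp}\nabla_\zeta^2\phi)+U\phi\ge c_1>0,\qquad U:=\frac{\tilde\kappa}\beta(a+\eta-\xi).
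\end{equation}

Let $W_1=\eps^{-1/3}$ in cases (a) and (c), and $W_1=\infty$ in case (b). With a small constant $\delta_0$ and a large constant $W_0$, to be chosen, define a width $W$ and a decreasing clock $t(\sigma)$ by
\[
W(\sigma)^2=\min\Big\{W_1^2,\ W_0^2+\frac{\delta_0}\eps\dist(\sigma,\partial I)\Big\},\qquad
t(\sigma)=t_++\frac1\eps\int_\sigma^{\sigma_+}\Big(1+\frac{\theta\mathsf e}{W^2}\Big).
\]
In all cases $\eps W^3\kappa\le\kappa$, $\eps W^2\le C\delta_0$ and $|\dot W|\le\delta_0/(\eps W)$. Moreover,
\begin{equation}\label{clock}
t(\sigma_-)-t_+\le\frac{|I|}\eps+\frac1{\eps W_1^2}\int_I\theta\mathsf e+C\ln(1/\eps).
\end{equation}
For $t=t(\sigma)$, put $Z=y-X(\sigma)/\eps$, $\zeta=Z/W(\sigma)$, and
\[
\underline u(t,y)=e^{\Psi}\,\phi(\sigma,\zeta)_+,\qquad \Psi=-E(\sigma)/\eps+p(\sigma)\cdot Z .
\]
This function is bounded independently of $\eps$. On an interval of the first kind, $p\cdot Z\le0$ on its support. On an interval of the second kind, $p\cdot Z\le CW\le C'+E/\eps$, because $E\ge c(\sigma-\sigma_-)$.

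\step{Step 2.} \emph{We have $\underline u\le e^{-C_0\eps}\Q\underline u$ for $t_++R<t\le t(\sigma_-)$.} In this step, constants do not depend on $\delta_0$ or $W_0$. Fix a point where $\underline u>0$, so that $|Z|\le CW$. Primes denote values at $(t-s,y+z)$. Put $\bar s=(\sigma'-\sigma)/\eps$. Then
\[
s-\bar s=\frac1\eps\int_\sigma^{\sigma'}\frac{\theta\mathsf e}{W^2}=O(W^{-2}),\qquad Z'=Z+z-\bar s\dot X+O(\eps).
\]
We use $\dot E=-L=\gamma-p\cdot\dot X$ and $\dot p=-h_x+\kappa p$. We also use $h(\eps y,p)=\gamma+\eps h_x\cdot Z+O(\eps)$, which holds because $\eps|Z|^2\le C$. These give
\[
\Psi'-\Psi=p\cdot z-h(\eps y,p)\bar s+p\cdot Z\int_\sigma^{\sigma'}\kappa+O(\eps).
\]
Let $\chi=p\cdot z-h(\eps y,p)s$. Since $\theta h(\eps y,p)=1+O(\eps W)$, it follows that
\begin{align*}
\Psi'-\Psi&=\chi+\frac1{\eps W^2}\int_\sigma^{\sigma'}\Big(\mathsf e-\eps W^3\kappa\,\frac\xi\beta\Big)+O(\eps+W^{-3})\\
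&\ge\chi+\frac{sU}{W^2}-C(\eps+W^{-3}).
\end{align*}
In the first line, $W$, $\xi$ and $\beta$ are frozen at $\sigma$. In the second we used $\eps W^3\kappa\le\kappa$, $0<\xi<R_0$ and the definition of $\mathsf e$. Furthermore,
\[
\zeta'=\zeta+\frac{z-s\dot X}W+O(\delta_0W^{-2}+W^{-3}).
\]
For the mean taken at $(\eps y,p)$, \eqref{moments} gives
\[
\langle z-s\dot X\rangle=O(\eps W),\qquad \big\langle(z-s\dot X)\otimes(z-s\dot X)\big\rangle=\langle s\rangle h_{pp}+O(\eps W).
\]
We insert the lower bound for $\Psi'-\Psi$ in $\Q\underline u$, then replace $\phi_+$ by the smaller function $\phi$, and expand. By \eqref{strict} and $\eps\le C\delta_0W^{-2}$,
\[
e^{-\Psi}e^{-C_0\eps}\Q\underline u\ge\phi+\frac1{W^2}\Big(c_1\langle s\rangle-C\delta_0-\frac C{W_0}\Big)\ge\phi,
\]
once $\delta_0$ is small and $W_0$ is large.

\step{Conclusion.} Say that $\mathsf P(\sigma,t)$ holds if $u\ge c\eps e^{-E(\sigma)/\eps}$ on a ball of radius $c$ in $\{t>t_0\}$, centered within distance $C$ of $(t,X(\sigma)/\eps)$. By (L), $\mathsf P(T_0(x),0)$ holds.

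Suppose that $\mathsf P(\sigma_+,\bar t)$ holds. For $t_+\le t\le t_++R$, the function $\underline u$ is at most $Ce^{-E(\sigma_+)/\eps}$, and it is supported within a bounded distance of $X(\sigma_+)/\eps$. By Lemma \ref{below}(b), we can choose $t_+=\bar t+O(1)$ and $c>0$ so that $c\eps\underline u\le u$ during this time and $c\underline u\le1$ everywhere. Lemma \ref{below}(a), with $m=\eps$, extends the inequality up to the time $t(\sigma_-)$. This gives $\mathsf P(\sigma_-,t(\sigma_-))$.

After finitely many intervals we reach $\sigma=0$, where $E=0$. By \eqref{clock},
\[
d_\eps\le\frac1{\eps W_1^2}\int_0^{T_0(x)}\theta\mathsf e+C\ln(1/\eps).
\]
For (a), take $\tilde\kappa$ equal to $\eta$ plus a sufficiently fine mollification of $\kappa$. Since $\tilde\kappa/\beta=(\hat\nu\tilde\kappa^2/2)^{1/3}$, we get $\int\theta\mathsf e\le\B(X)+C\eta^{2/3}$, and we take $\eta$ small. For (b) and (c), take $\tilde\kappa=\eta=1/2$. All choices, including the subdivision, then depend only on the bounds in Proposition \ref{reg} and on a lower bound for $T_0(x)$.
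\end{proof}

\section{The final argument}\label{sec5}

\begin{proof}[Proof of Theorems \ref{main} and \ref{rate}]
Let $x_\eps\to x\notin G$. If $t\le(T_0(x_\eps)+\Delta_\eps)/\eps-C_0$, every chain with $(t-\sigma_n/\eps,y_n)\in\mathcal O$ belongs to $\mathcal H$. By Propositions \ref{above} and \ref{upper}, $u(t,x_\eps/\eps)\to0$ uniformly over these times, for both choices of $\Delta_\eps$. Choice (b), with $x_\eps=x$, gives the lower bound in Theorem \ref{main}. Choice (a) gives the lower bound in Theorem \ref{rate}(a): if that bound failed on a compact set, it would fail along a convergent sequence $x_\eps$.

For the upper bounds, combine Proposition \ref{lower} with Lemma \ref{below}(c). For each fixed $\varrho$, we obtain
\[
u\ge m_0\qquad\text{for }|y-x/\eps|\le\varrho,\quad t\ge T_0(x)/\eps+d_\eps+C\ln(1/\eps),
\]
where $m_0$ does not depend on $\varrho$. We now raise $m_0$ to $\ell u_*(x)$ in a bounded time.

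For \eqref{km}, each use of \eqref{renewal} replaces a lower bound $m$ by $(\Su(x)-o(1))(1-e^{-m\int\omega})$. The price is a delay $R$ and a loss $R$ in the radius. The iterates of the limiting map converge to $u_*(x)$, so a bounded number of steps is enough. For \eqref{kpp}, compare with the equation whose growth rate is $\inf r$, started from $m_0$ on the ball of radius $\varrho$. As $\varrho\to\infty$, its solution at the center converges on bounded time intervals to a solution of the logistic differential equation, which tends to $1$. In both cases,
\[
t^-_\eps(x)\le t^+_\eps(x)\le T_0(x)/\eps+d_\eps+C\ln(1/\eps).
\]
Case (a) of Proposition \ref{lower}, applied to a path with $\B(X)=T_1(x)$, completes the proof of Theorem \ref{main}. Case (c) completes that of Theorem \ref{rate}(a). Finally, $\nu\ge c$ almost everywhere on $\{\kappa>0\}$, so $\B(X)=0$ if and only if $\kappa\equiv0$, that is, if and only if $\gamma$ is constant. Case (b) then gives Theorem \ref{rate}(b).
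\end{proof}

\begin{proof}[Proof of Corollary \ref{radial}]
The function $\bar h$ is nonincreasing in $\varrho$. We first check that $\gamma_*$ increases strictly with the value of the landscape. For \eqref{kpp}, $\gamma_*=2r$. For \eqref{km}, put $f(\alpha)=\ln\int\K(z)e^{\alpha z_1}\md z$ and $g(\gamma)=\ln\int\omega(i)e^{-\gamma i}\md i$. These functions are strictly convex, with $f'>0>g'$ for $\alpha>0$. The pair $(\alpha_*,\gamma_*)$ solves
\[
\ln\Su+f(\alpha)+g(\gamma)=0,\qquad\alpha f'(\alpha)+\gamma g'(\gamma)=0 .
\]
Its derivatives $\alpha_S,\gamma_S$ with respect to $\ln\Su$ satisfy $1+f'\alpha_S+g'\gamma_S=0$ and $\alpha f''\alpha_S+\gamma g''\gamma_S=1$. If $\gamma_S\le0$, the second relation gives $\alpha_S>0$, which contradicts the first. So $\gamma_S>0$.

Let $X$ be an admissible path from $x$ to $0$, and put $\varrho(\sigma)=\min_{[0,\sigma]}|X|$. The function $1/\gamma_*(\varrho(\sigma))$ is nonincreasing. Integration by parts and \eqref{adm} give $\int_0^TL/\gamma_*(\varrho)\le0$. On the other hand,
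\[
L(X,\dot X)\ge\alpha_*(\varrho)|\dot X|-\bar h(|X|,\alpha_*(\varrho))\ge\alpha_*(\varrho)|\dot X|-\gamma_*(\varrho).
\]
Therefore
\[
T\ge\int_0^T\frac{|\dot X|}{c_*(\varrho)}\,\md\sigma\ge\int_0^{|x|}\frac{\md\varrho}{c_*(\varrho)} .
\]
Equality forces $X$ to run along the segment from $x$ to $0$ with speed $c_*$. This path has $L=0$, so it is the unique optimal path. Along it, $\gamma=\gamma_*$, $\nu=\nu_*$ and $|\dot\gamma|=c_*|\gamma_*'|$. Substitution in \eqref{T1} gives the formula for $T_1$. For \eqref{kpp}, we have $c_*=2\sqrt r$ and $\gamma_*=\nu_*=2r$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} M. Alfaro, A. Ducrot, Sharp interface limit of the Fisher-KPP equation, \emph{Commun. Pure Appl. Anal.} 11 (2012), 1--18.
\bibitem{Bram} M. Bramson, Convergence of solutions of the Kolmogorov equation to travelling waves, \emph{Mem. Amer. Math. Soc.} 44 (1983), no. 285.
\bibitem{Diek} O. Diekmann, Run for your life. A note on the asymptotic speed of propagation of an epidemic, \emph{J. Differential Equations} 33 (1979), 58--73.
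\bibitem{ES} L. C. Evans, P. E. Souganidis, A PDE approach to geometric optics for certain semilinear parabolic equations, \emph{Indiana Univ. Math. J.} 38 (1989), 141--172.
\bibitem{FZ} M. Fang, O. Zeitouni, Slowdown for time inhomogeneous branching Brownian motion, \emph{J. Stat. Phys.} 149 (2012), 1--9.
\bibitem{FRZ} G. Faye, J.-M. Roquejoffre, M. Zhang, Sharp asymptotics for a transport model with a nonlocal condition of the Fisher-KPP type at the boundary, arXiv:2609.03869 (2026).
\bibitem{Fr} M. Freidlin, Limit the large deviations and reaction-diffusion equations, \emph{Ann. Probab.} 13 (1985), 639--675.
\bibitem{FL} M. Freidlin, T.-Y. Lee, Wave front propagation and large deviations for diffusion-transmutation process, \emph{Probab. Theory Related Fields} 106 (1996), 39--70.
\bibitem{Gart} J. G\"artner, Location of wave fronts for the multi-dimensional KPP equation and Brownian first exit densities, \emph{Math. Nachr.} 105 (1982), 317--351.
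\bibitem{Hager} W. W. Hager, Lipschitz continuity for constrained processes, \emph{SIAM J. Control Optim.} 17 (1979), 321--338.
\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre, L. Ryzhik, The logarithmic delay of KPP fronts in a periodic medium, \emph{J. Eur. Math. Soc.} 18 (2016), 465--505.
\bibitem{KMcK} W. O. Kermack, A. G. McKendrick, A contribution to the mathematical theory of epidemics, \emph{Proc. Roy. Soc. London Ser. A} 115 (1927), 700--721.
\bibitem{LW} K.-Y. Lam, C.-H. Wu, On the logarithmic correction of transition fronts in shifting environments, arXiv:2509.11521 (2025).
\bibitem{MZ} P. Maillard, O. Zeitouni, Slowdown in branching Brownian motion with inhomogeneous variance, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016), 1144--1160.
\bibitem{Mal} B. Mallein, Maximal displacement of a branching random walk in time-inhomogeneous environment, \emph{Stochastic Process. Appl.} 125 (2015), 3958--4019.
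\bibitem{NRR} J. Nolen, J.-M. Roquejoffre, L. Ryzhik, Power-like delay in time inhomogeneous Fisher-KPP equations, \emph{Comm. Partial Differential Equations} 40 (2015), 475--505.
\bibitem{PS} B. Perthame, P. E. Souganidis, Front propagation for a jump process model arising in spatial ecology, \emph{Discrete Contin. Dyn. Syst.} 13 (2005), 1235--1246.
\bibitem{Thieme} H. R. Thieme, Asymptotic estimates of the solutions of nonlinear integral equations and asymptotic speeds for the spread of populations, \emph{J. Reine Angew. Math.} 306 (1979), 94--121.
\bibitem{Watson} N. A. Watson, A theory of subtemperatures in several variables, \emph{Proc. London Math. Soc.} (3) 26 (1973), 385--417.
\end{thebibliography}

\end{document}
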